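\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}{\mathbb}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}
\newcommand{\prim}{\mathrm{prim}}

\begin{document}

\title{On the torsion order of pencils of hypersurfaces via reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the decomposition of the diagonal for the generic fiber $X$ of a very general pencil of degree $d\geq 3$ hypersurface sections of a smooth complex projective variety. We show that, in every dimension, the torsion order of $X$ over $\bb C(t)$ relative to any proper closed subset is divisible by $\lcm(1,\dots,d-1)$. For hypersurfaces of large dimension this determines the prime divisors of the torsion order. For $(2,3)$-complete intersections and quartics of large dimension it gives the exact values $2$ and $6$. The key step uses a reflection to transport a decomposition of the diagonal to a hyperplane section. As an application, for all but finitely many degrees and dimensions, the generic fiber of a very general pencil of hypersurfaces is determined by its stable birational type.
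\end{abstract}

\section{Introduction}

The torsion order measures how far a variety is from being rational. For a smooth projective variety $X$ of dimension $n$ over a field, $\Tor(X)$ is the smallest $N\geq 1$ for which
$$N\cdot\Delta_X=X\times z+\Gamma\in\CH_n(X\times X),$$
where $z$ is a zero-cycle and $\Gamma$ does not dominate the first factor. If there is no such $N$, then $\Tor(X)=\infty$, which we regard as divisible by every integer. Retract rational varieties, and in particular stably rational ones, have torsion order one. A Fano hypersurface of degree $d$ has torsion order dividing $d!$, see \cite{CL}.

Lower bounds for very general complex hypersurfaces come from the degeneration method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Schreieder \cite{Sch} showed that every $m\leq d-\log_2 n$ divides the torsion order, and Lange--Schreieder \cite{LS} enlarged this range. Recently Hotchkiss \cite{Hot} for $d\geq5$, and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} for $d\geq 4$, excluded a decomposition of the diagonal in all dimensions by an obstruction at the prime $2$. Liang--Xu \cite{LX} extended this to complete intersections with an equation of degree at least four.

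These results do not reach cubics or $(2,3)$-complete intersections. Engel--de Gaay Fortman--Schreieder \cite{EFS} settled the very general cubic threefold. Fiammengo--L\"uders \cite{FL} reduced the $(2,3)$-case in dimension $n+1$ to the cubic case in dimension $n$, using Voisin's computation of the essential $\CH_0$-dimension of cubics \cite{Voi17}.

Over non-closed fields, Chatzistamatiou--Levine \cite{CL} and Colliot-Th\'el\`ene \cite{CT16} found cubics of large dimension with a rational point and no decomposition of the diagonal. When the ground field contains $\bb C$, their constructions need more and more parameters as the dimension grows. Colliot-Th\'el\`ene \cite[\S7]{CT18} asks how large the dimension can be over a given field.

In this article we work over the one-parameter field $K=\bb C(t)$, and obtain a bound which does not depend on the dimension. It holds for the torsion order $\Tor(X,Z)$ relative to a closed subset $Z$ (Definition \ref{def:tor}).

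\begin{theorem}\label{thm:main}
Let $n\geq1$ and $d\geq3$, and let $W\subset\bb P^M_{\bb C}$ be a smooth projective variety of dimension $n+1$. Let $F$ and $G$ be very general forms of degree $d$ and
$$X:=W_K\cap\{F+tG=0\}.$$
Then for every closed subset $Z\subsetneq X$ we have
$$\lcm(1,2,\dots,d-1)\ \big|\ \Tor(X,Z).$$
\end{theorem}

\begin{corollary}\label{cor:essdim}
The torsion order of $X$ is divisible by $\lcm(1,\dots,d-1)$, and its essential $\CH_0$-dimension is $n$. Over $K$, the variety $X$ is not retract rational and is not stably birational to a variety of smaller dimension.
\end{corollary}

Taking for $W$ a quadric and $d=3$, this covers $(2,3)$-complete intersections of every dimension. The next corollary shows that for hypersurfaces the range of primes in Theorem \ref{thm:main} is optimal.

\begin{corollary}\label{cor:sharp}
Assume that $W$ is a complete intersection of $r\geq0$ quadrics, and that $n$ is sufficiently large in terms of $r$ and $d$. Then
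$$\lcm(1,\dots,d-1)\ \big|\ \Tor(X)\ \big|\ (d-1)!.$$
In particular a prime $p$ divides $\Tor(X)$ if and only if $p<d$. Moreover $\Tor(X)=2$ if $d=3$, and $\Tor(X)=6$ if $d=4$.
\end{corollary}

For hypersurfaces the obstruction is cohomological, so it also distinguishes stable birational types. We say that \emph{generic Torelli holds for $(d,n)$} if a very general complex hypersurface of degree $d$ and dimension $n$ is determined, among all smooth ones, by the rational Hodge structure on its primitive cohomology. By work of Donagi, Cox--Green and Voisin this is true with finitely many exceptions \cite{Voi22}.

\begin{corollary}\label{cor:torelli}
Let $W=\bb P^{n+1}$ with $n\geq3$, and let $X'$ be a smooth projective $K$-variety which is stably birational to $X$.
\begin{enumerate}
\item[(i)] A correspondence defined over $K$ embeds the rational primitive cohomology of $X_{\bar K}$ into $H^n(X'_{\bar K})$.
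\item[(ii)] If $X'$ is a hypersurface of degree $d$ in $\bb P^{n+1}_K$ and generic Torelli holds for $(d,n)$, then $X'\cong X$.
\end{enumerate}
\end{corollary}

\begin{remark}
These statements concern $X$ over $K$, not over $\bar K$. We do not decide whether very general \emph{complex} cubics of dimension at least four, or $(2,3)$-complete intersections of large dimension, admit a decomposition of the diagonal. Our obstruction uses the ramification of the family at $t=0$, and gives no information once arbitrary roots of $t$ are adjoined.
\end{remark}

\subsection{Outline of the proofs}

Let $e\geq2$. We consider correspondences which do not dominate the first factor and which act on primitive cohomology modulo $e$ by a scalar $N$. On the hypersurface $\{f+\tau\ell z^e=0\}$ of degree $e+1$, the parameter $\tau$ twists the reflection $z\mapsto\zeta_e z$. In Section \ref{sec:reflection} we show that such a correspondence induces one on the fixed divisor $\{f=0\}$, with the same scalar $N$.

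This step uses up the parameter $\tau$. In Section \ref{sec:chain} we observe that, for the equation
$$x_0^{e+1}+x_1^{e+1}+t\,x_1x_2^e+x_2x_3^e+\dots+x_nx_{n+1}^e,$$
a monomial substitution produces $\tau$ from $t$ and leaves a new parameter $t'$ in the equation of the fixed divisor. The step can therefore be repeated:
$$\dim n\ \rightsquigarrow\ \dim n-1\ \rightsquigarrow\ \cdots\ \rightsquigarrow\ \dim 1.$$
On a curve of positive genus the scalar is zero. In Section \ref{sec:main} we pass to very general pencils by specialization.

The comparison with the fixed divisor is in the spirit of Smith theory. For rational surfaces, Bogomolov--Prokhorov \cite{BP} showed that a fixed curve of positive genus gives a stable equivariant obstruction. The use of a scalar action and of transposition to control all closed subsets $Z$ follows Voisin's proof of \cite[Thm.~1.3]{Voi17}. That essential dimension lets one pass from cubics to higher degrees is the idea of \cite{FL}. The link between cohomological obstructions and variation of stable birational types is due to Voisin \cite{Voi26}.

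\section{Degenerate correspondences and relative torsion orders}

In this section we collect the facts on correspondences that we need. Varieties are geometrically integral, and $\Lambda$ is $\bb Z$ or $\bb Z/e$. We write $\CH(-,\Lambda)=\CH(-)\otimes\Lambda$.

\begin{definition}\label{def:tor}\cite[Def.~3.3]{LS}
Let $X$ be a variety over a field $\kappa$ and $Z\subsetneq X$ a closed subset. Then $\Tor(X,Z)$ is the order of the diagonal point in $\CH_0((X\setminus Z)_{\kappa(X)})$.
\end{definition}

By the localization sequence, $\Tor(X,Z)$ divides $N$ if and only if
\begin{equation}\label{eq:decomposition}
N\Delta_X=\Gamma+\Gamma'
\end{equation}
in the Chow group, with $\Gamma$ supported on $D\times X$ for some closed $D\subsetneq X$ and $\Gamma'$ supported on $X\times Z$. The \emph{essential $\CH_0$-dimension} \cite{Voi17} is the least dimension of a closed subset $Z$ such that $\CH_0(Z_L)\to\CH_0(X_L)$ is surjective for all fields $L\supset\kappa$.

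\begin{definition}
Let $X$ be smooth and projective of dimension $n$. A class $\Gamma\in\CH^n(X\times X,\Lambda)$ is \emph{degenerate} if it vanishes on $U\times X$ for some dense open $U\subset X$.
\end{definition}

\begin{lemma}\label{lem:ideal}
A class $\Gamma$ is degenerate if and only if $\Gamma_*=0$ on $\CH_0(X_L,\Lambda)$ for every field $L\supset\kappa$. In particular the degenerate classes form a two-sided ideal for composition.
\end{lemma}

\begin{proof}
Every zero-cycle on the smooth variety $X_L$ can be moved into $U_L$, which proves one implication. For the converse apply $\Gamma_*$ to the diagonal point. The result is the restriction of $\Gamma$ to the generic point of the first factor.
\end{proof}

The following is the usual specialization argument, compare \cite[Lem.~3.8]{LS}. Note that the residue field is not extended.

\begin{lemma}\label{lem:specialization}
Let $\mathcal X$ be smooth and separated of finite type over a discrete valuation ring. Assume that its generic fiber $X$ and special fiber $X_0$ are varieties.
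\begin{enumerate}
\item[(a)] Let $Z\subsetneq X$ be closed and $Z_0$ the special fiber of its closure. Then $Z_0\neq X_0$ and $\Tor(X_0,Z_0)\mid\Tor(X,Z)$.
\item[(b)] If $\mathcal X$ is projective, then degenerate classes specialize to degenerate classes.
\end{enumerate}
\end{lemma}

\begin{proof}
The special fiber of the closure of a closed subset $D\subsetneq X$ has dimension at most $\dim D$. The specialization map $\CH(X\times X)\to\CH(X_0\times X_0)$ of \cite[\S20.3]{Ful} sends the diagonal to the diagonal. It sends any cycle to a cycle supported on the special fiber of the closure of its support. This gives (b), and applied to \eqref{eq:decomposition} it gives (a).
\end{proof}

\begin{lemma}\label{lem:stable}
Let $X$ and $X'$ be stably birational smooth projective varieties of dimensions $n$ and $n'$. Then there are $\varphi\in\CH_n(X\times X')$ and $\psi\in\CH_{n'}(X'\times X)$ such that $\Delta_X-\psi\circ\varphi$ is degenerate.
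\end{lemma}

\begin{proof}
Let $\varphi$ be the composition of the closures of the graphs of
$$X\hookrightarrow X\times\bb P^a\dashrightarrow X'\times\bb P^b\to X',$$
and define $\psi$ in the same way from the inverse birational map. By \cite[Ex.~16.1.11]{Ful} and the projective bundle formula, they induce mutually inverse maps on $\CH_0$ over every extension field. Now apply Lemma \ref{lem:ideal}.
\end{proof}

Until the end of Section \ref{sec:chain} we fix $e\geq2$ and put $\Lambda=\bb Z/e$. All fields contain an algebraically closed field $k$ in which $e(e+1)$ is invertible. Cohomology is \'etale cohomology with coefficients in $\Lambda$. We trivialize Tate twists and write $\cl$ for the cycle class.

Let $X\subset\bb P^{n+1}_\kappa$ be a smooth hypersurface of degree $e+1$ with hyperplane class $h$. Since $\deg h^n\equiv1$ modulo $e$, the class
\begin{equation}\label{eq:pi}
\pi_X:=\Delta_X-\sum_{a=0}^n h^a\times h^{n-a}\in\CH^n(X\times X,\Lambda)
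\end{equation}
is a symmetric idempotent. By the Lefschetz theorem and Poincar\'e duality,
$$H^*(X_{\bar\kappa})=P(X)\oplus\bigoplus_{a=0}^n\Lambda h^a,$$
where $P(X)\subset H^n(X_{\bar\kappa})$ is the primitive cohomology. It is a free $\Lambda$-module, and $\pi_X$ is the projector onto it.

\begin{definition}
Let $I(X)\subset\Lambda$ be the set of all $N$ for which there is a degenerate class $\Gamma\in\CH^n(X\times X,\Lambda)$ such that $\pi_X\circ\Gamma\circ\pi_X$ acts on $P(X)$ as multiplication by $N$.
\end{definition}

Here $\Gamma$ must be defined over $\kappa$. Clearly $I(X)\subset I(X_L)$ for every extension $L/\kappa$.

\begin{lemma}\label{lem:HS}
Let $N\in I(X)$. Then there is a degenerate class $\Gamma$ such that
$$\cl(\Gamma-N\pi_X)=0\in H^{2n}(X\times_\kappa X).$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ideal} we may choose $\Gamma$ degenerate, acting by $N$ on $P(X)$, with $\Gamma=\pi_X\circ\Gamma\circ\pi_X$. The class $\gamma=\cl(\Gamma-N\pi_X)$ is fixed by the correspondence $\Pi=\pi_X\times\pi_X$. Its image over $\bar\kappa$ lies in $P(X)\otimes P(X)=\operatorname{End}P(X)$ and is zero.

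Now $\Pi$ acts on the Hochschild--Serre spectral sequence
$$H^p(\kappa,H^q((X\times X)_{\bar\kappa}))\Rightarrow H^{p+q}(X\times X),$$
and it acts by zero on the rows $q\neq2n$. Hence $\Pi$ is nilpotent on the kernel of $H^{2n}(X\times X)\to H^{2n}((X\times X)_{\bar\kappa})$. Since $\Pi\gamma=\gamma$, we get $\gamma=0$.
\end{proof}

\section{Reflections and descent to the fixed divisor}\label{sec:reflection}

Let $\mu=\mu_e$. We use equivariant Chow groups and equivariant cohomology, both defined by approximating the Borel construction by smooth varieties \cite{EG}. Let $c$ denote the first Chern class of the tautological character of $\mu$.

\begin{lemma}\label{lem:trivial}
Let $\mu$ act trivially on a smooth variety $S$. Then $\CH_\mu^*(S,\Lambda)=\CH^*(S,\Lambda)[c]$. Suppose that
$$\cl(a_0+a_1c+a_2c^2+\cdots)=c\cdot\eta$$
with $a_i\in\CH^*(S,\Lambda)$ and $\eta\in H^*_\mu(S)$. Then $\cl(a_1)$ is the image of $\eta$ in $H^*(S)$.
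\end{lemma}

\begin{proof}
The Borel construction is the complement of the zero section in the line bundle $\mathcal O(-e)$ on $S\times\bb P^\infty$. This bundle has trivial first Chern class modulo $e$. The localization sequence gives the first claim, and the Gysin sequence gives an exact sequence of $\Lambda[c]$-modules
$$0\to H^*(S)[c]\to H^*_\mu(S)\to H^{*-1}(S)[c]\to0.$$
So multiplication by $c$ is injective on $H^*_\mu(S)$. The forgetful map to $H^*(S)$ kills $c$, whence $\cl(a_0)=0$. Cancelling $c$ gives $\eta=\cl(a_1+a_2c+\cdots)$, and we apply the forgetful map again.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $n\geq2$, and let $f,\ell\in\kappa[x_0,\dots,x_n]$ be forms of degrees $e+1$ and $1$. Assume that
$$Y:=\{f=0\}\subset\bb P^n_\kappa\qquad\text{and}\qquad V:=\{f+\ell z^e=0\}\subset\bb P^{n+1}_\kappa$$
are smooth. Let $\tau$ be a variable and
$$X:=\{f+\tau\ell z^e=0\}\subset\bb P^{n+1}_{\kappa(\tau)}.$$
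Then $I(X)\subset I(Y)$.
\end{proposition}

\begin{proof}
Let $\mu$ act on $V$ by $z\mapsto\zeta z$, and on the affine line with coordinate $\sigma$ by $\sigma\mapsto\zeta\sigma$. Linearize $\mathcal O_V(1)$ so that the $x_a$ are invariant. Put $\tau=\sigma^e$. Using the invariant coordinate $z/\sigma$, we have
\begin{equation}\label{eq:twist}
X=(V\times\Spec\kappa(\sigma))/\mu,
\end{equation}
where the action is free. We write $i$ for the inclusion of $Y=\{z=0\}$ into $V$, and also for that of $Y_{\kappa(\tau)}$ into $X$. Let $N\in I(X)$ and choose $\Gamma$ as in Lemma \ref{lem:HS}.

\medskip
\emph{Step 1: restricting the first factor.} Consider
$$\Gamma_1:=(i\times\mathrm{id})^*\Gamma\in\CH^n(Y\times_\kappa X,\Lambda).$$
Its restriction to the generic point $y$ of $Y_{\kappa(\tau)}$ is $\Gamma_*[y]$, which is zero by Lemma \ref{lem:ideal}. Hence $\Gamma_1$ is represented by a cycle lying over a proper closed subset $D\subset Y_{\kappa(\tau)}$.

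Pull this cycle back to $(Y\times V)_{\kappa(\sigma)}$ and take its closure in $Y\times V\times\bb A^1$. We obtain an invariant cycle, hence a class
$$\widetilde\Gamma\in\CH^n_\mu(Y\times V\times\bb A^1,\Lambda).$$
Let $\Gamma_0\in\CH^n_\mu(Y\times V,\Lambda)$ be its restriction to $\sigma=0$. The closure of $D_{\kappa(\sigma)}$ in $Y\times\bb A^1$ does not contain $Y\times\{0\}$. Therefore $\Gamma_0$ vanishes on $U\times V$ for some dense open $U\subset Y$.

\medskip
\emph{Step 2: specializing the relation.} Formula \eqref{eq:pi} defines an equivariant class $\pi_V$. Put
$$\theta:=(i\times\mathrm{id})^*\pi_V\in\CH^n_\mu(Y\times V,\Lambda).$$
Under \eqref{eq:twist}, the class $\widetilde\Gamma-N\theta$ restricts over $\kappa(\sigma)$ to $(i\times\mathrm{id})^*(\Gamma-N\pi_X)$, whose cycle class is zero. So there is an invariant open neighbourhood $B\subset\bb A^1$ of $0$ such that $\cl(\widetilde\Gamma-N\theta)$ vanishes in $H^{2n}_\mu(Y\times V\times(B\setminus0))$.

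By the Gysin sequence, over $B$ this class is the pushforward from $\sigma=0$ of some $\eta\in H^{2n-2}_\mu(Y\times V)$. The normal bundle of $\{\sigma=0\}$ has first Chern class $c$. The self-intersection formula gives
\begin{equation}\label{eq:key}
\cl(\Gamma_0-N\theta)=c\cdot\eta\in H^{2n}_\mu(Y\times V).
\end{equation}

\medskip
\emph{Step 3: restricting the second factor.} We restrict \eqref{eq:key} to $Y\times Y$, where $\mu$ acts trivially. The normal bundle of $Y$ in $V$ has first Chern class $h+c$, so
$$\theta|_{Y\times Y}=(h+c)\cdot\Delta_Y-\sum_{a=0}^nh^a\times h^{n-a}.$$
The coefficient of $c$ in this class is $\Delta_Y$. Let $\Gamma_Y\in\CH^{n-1}(Y\times Y,\Lambda)$ be the coefficient of $c$ in $\Gamma_0|_{Y\times Y}$. It vanishes on $U\times Y$, so it is degenerate. By Lemma \ref{lem:trivial},
$$\cl(\Gamma_Y-N\Delta_Y)=\eta_0|_{Y\times Y},$$
where $\eta_0\in H^{2n-2}(Y\times V)$ is the image of $\eta$.

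The action of $\eta_0|_{Y\times Y}$ on the middle cohomology of $Y$ factors as
$$H^{n-1}(Y_{\bar\kappa})\xrightarrow{\eta_{0*}}H^{n-1}(V_{\bar\kappa})\xrightarrow{i^*}H^{n-1}(Y_{\bar\kappa}).$$
Since $V$ is a smooth hypersurface of dimension $n$, the middle group is zero or is generated by a power of $h$. In both cases $\pi_Y$ kills its image. Hence $\pi_Y\circ\Gamma_Y\circ\pi_Y$ acts on $P(Y)$ by $N$, that is, $N\in I(Y)$.
\end{proof}

\section{Hypersurfaces of chain type}\label{sec:chain}

\begin{definition}\label{def:chain}
For $n\geq1$ let
$$f_n(t):=x_0^{e+1}+x_1^{e+1}+t\,x_1x_2^e+\sum_{a=2}^{n}x_ax_{a+1}^e,$$
and let $C_n:=\{f_n(t)=0\}\subset\bb P^{n+1}_{k(t)}$.
\end{definition}

\begin{lemma}\label{lem:smooth}
The hypersurface $C_n$ is smooth.
\end{lemma}

\begin{proof}
Write $f_n=m_0+\dots+m_{n+1}$, with the terms in the displayed order. Consider a common zero of the partial derivatives. The equations $x_a\partial_af_n=0$ read
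$$(e+1)m_0=0,\quad (e+1)m_1+m_2=0,\quad em_a+m_{a+1}=0\ \ (2\leq a\leq n),\quad em_{n+1}=0.$$
So all $m_a$ vanish, and in particular $x_0=x_1=0$. If $x_0=\dots=x_a=0$ with $1\leq a\leq n$, then $\partial_af_n=0$ gives $x_{a+1}=0$. Hence all coordinates vanish.
\end{proof}

\begin{theorem}\label{thm:chain}
For every $n\geq1$ we have $I(C_n)=0$.
\end{theorem}

\begin{proof}
We use induction on $n$. A degenerate class on the curve $C_1$ is a combination of fibers of the first projection, so it acts by zero on $P(C_1)$. This is a free $\Lambda$-module of rank $e(e-1)>0$. Hence $I(C_1)=0$.

Let $n\geq2$ and $\kappa=k(t')$. Embed $k(t)$ into $\kappa(\tau)$ by
$$t\longmapsto t'\tau^{(-e)^{n-1}},$$
and substitute $x_a\mapsto\tau^{(-e)^{n-a}}x_a$ for $2\leq a\leq n$. Since $(-e)^{n-a}+e(-e)^{n-a-1}=0$, the powers of $\tau$ cancel in every term except the last. The equation becomes
$$f_{n-1}(t')+\tau\,x_nx_{n+1}^e=0.$$
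By Lemma \ref{lem:smooth} we may apply Proposition \ref{prop:descent} with $f=f_{n-1}(t')$ and $\ell=x_n$. We get
$$I(C_n)\subset I\big((C_n)_{\kappa(\tau)}\big)\subset I(C_{n-1})=0.$$
\end{proof}

\section{Main theorem}\label{sec:main}

From now on $k=\bb C$ and $K=\bb C(t)$. Let $k_0\subset\bb C$ be a countable algebraically closed field of definition of $W$. We call $F,G$ \emph{very general} if their coefficients are algebraically independent over $k_0$. By Bertini's theorem $X$ is then a smooth variety.

\begin{definition}\label{def:family}
Let $F_0,G_0$ be forms of degree $d$ with coefficients in $\bb C(\varepsilon)$. Choose a countable field $k_1$ with $k_0\subset k_1\subset\bb C$ such that $F_0,G_0$ are defined over $k_1(\varepsilon)$. Choose complex forms $F',G'$ of degree $d$ whose coefficients are algebraically independent over $k_1$. The \emph{perturbation} of $F_0+tG_0$ is
$$(F_0+\varepsilon F')+t(G_0+\varepsilon G').$$
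\end{definition}

The coefficients of $F_0+\varepsilon F'$ and $G_0+\varepsilon G'$ are algebraically independent over $k_0$. Hence there is a $k_0$-isomorphism $\bb C\cong\overline{\bb C(\varepsilon)}$ which carries $F+tG$ to the perturbation. Under this isomorphism, any finite collection of closed subsets, cycles and rational equivalences on $X$ and $X\times X$ is defined over $\Omega(t)$ for a finite extension $\Omega$ of $\bb C(\varepsilon)$.

Choose a discrete valuation of $\Omega$ above $\varepsilon=0$, and let $R\subset\Omega(t)$ be the ring of its Gauss extension. Then $R$ is a discrete valuation ring, and its residue field is $K$ itself. We use this ring twice.

\medskip

First let $W=\bb P^{n+1}$. Then $F+tG$ is a Lefschetz pencil, and its monodromy representation on $H^n_\prim(-,\bb Q)$ is nontrivial and absolutely irreducible \cite[\S4.4]{Del}. A class $\Gamma\in\CH^n(X\times_KX)$ commutes with monodromy and preserves integral cohomology. It therefore acts on primitive cohomology by an integer $\lambda(\Gamma)$. The transpose acts by the adjoint, so $\lambda(\Gamma^t)=\lambda(\Gamma)$.

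\begin{proposition}\label{prop:hypersurface}
Let $W=\bb P^{n+1}$ and $d=e+1\geq3$.
\begin{enumerate}
\item[(a)] If $\Gamma\in\CH^n(X\times_KX)$ is degenerate, then $e\mid\lambda(\Gamma)$.
\item[(b)] For every closed $Z\subsetneq X$ we have $e\mid\Tor(X,Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The form $f_n(t)$ of Definition \ref{def:chain} is linear in $t$. By Lemma \ref{lem:smooth}, its perturbation defines a smooth projective $R$-scheme with special fiber $C_n$. By Lemma \ref{lem:specialization}(b), $\Gamma$ specializes to a degenerate class on $C_n$. By smooth and proper base change, and the compatibility of cycle classes with specialization, this class acts on $P(C_n)$ by $\lambda(\Gamma)$ modulo $e$. Theorem \ref{thm:chain} gives (a).

For (b), let $N\Delta_X=\Gamma+\Gamma'$ be as in \eqref{eq:decomposition}. Both $\Gamma$ and the transpose of $\Gamma'$ are degenerate. Hence $N=\lambda(\Gamma)+\lambda(\Gamma')$ is divisible by $e$.
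\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $e$ with $2\leq e\leq d-1$. We show that $e\mid\Tor(X,Z)$.

Choose a point $o\in W(k_0)$ and coordinates on $\bb P^M$ such that the functions $y_a=x_a/x_0$, for $1\leq a\leq n+1$, are local parameters of $W$ at $o$. Let $W^\circ\subset W\cap\{x_0\neq0\}$ be an open neighbourhood of $o$ on which $y=(y_1,\dots,y_{n+1})$ is \'etale and has no other zero.

Let $f,g\in\bb C[u_1,\dots,u_{n+1}]$ be very general polynomials of degree $e+1$. Since $e+1\leq d$,
$$F_0:=x_0^d\,f(y/\varepsilon)\qquad\text{and}\qquad G_0:=x_0^d\,g(y/\varepsilon)$$
are forms of degree $d$. We identify $F+tG$ with the perturbation of $F_0+tG_0$. We may assume that $\Tor(X,Z)$ is finite, and we choose $\Omega$ so that $Z$ and a relation \eqref{eq:decomposition} with $N=\Tor(X,Z)$ are defined over $\Omega(t)$.

Consider the $R$-scheme
$$\mathcal X:=\Big\{y=\varepsilon u,\quad f(u)+tg(u)+\varepsilon\,\frac{F'+tG'}{x_0^d}=0\Big\}\subset(W^\circ\times\bb A^{n+1})_R.$$
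Its generic fiber is a model over $\Omega(t)$ of the open subset $X\cap W^\circ_K$. Its special fiber is
$$X_0=\{f+tg=0\}\subset\bb A^{n+1}_K,$$
which is smooth of dimension $n$. As $\mathcal X$ is cut out by $n+2$ equations in a smooth $R$-scheme of relative dimension $2n+2$, it is smooth over $R$.

By Lemma \ref{lem:specialization}(a) there is a closed subset $Z_0\subsetneq X_0$ with $\Tor(X_0,Z_0)\mid N$. Now $X_0\setminus Z_0$ is a dense open subset of the generic fiber of a very general pencil of hypersurfaces of degree $e+1$ in $\bb P^{n+1}$. Proposition \ref{prop:hypersurface}(b) gives $e\mid\Tor(X_0,Z_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:essdim}]
A relation $N\Delta_X=X\times z+\Gamma$ shows that $\Tor(X,Z)\mid N$, where $Z$ is the support of $z$. This proves the first claim, and hence that $X$ is not retract rational. If $\CH_0$ were universally supported on a closed subset $Z\subsetneq X$, then $\Tor(X,Z)=1$, contradicting Theorem \ref{thm:main}.

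Finally, suppose that $X$ is stably birational to $X'$ with $\dim X'<n$. We may take $X'$ smooth and projective. Let $\varphi,\psi$ be as in Lemma \ref{lem:stable}, and let $Z\subset X$ be the image of the support of a cycle representing $\psi$. Then $\dim Z<n$, and $\psi\circ\varphi$ is supported on $X\times Z$. Again $\Tor(X,Z)=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
It remains to prove the upper bound, for which we adapt Roitman's argument with lines \cite{CL}. Let $\Phi_0,\dots,\Phi_r$ be the equations of $X$, of degrees $d_0=d$ and $d_1=\dots=d_r=2$, and put $m=\sum_j(d_j-1)$.

Enlarging a linear subspace of $X$ of dimension less than $m$ by one point amounts to solving homogeneous equations whose number and degrees are bounded in terms of $r$ and $d$. By the Tsen--Lang theorem, for $n$ large, $X$ therefore contains a linear subspace $A\cong\bb P^m_K$.

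Let $L=K(X)$ and let $x\in X(L)$ be the diagonal point. For $v\in A_L$ we have $\Phi_j(x)=\Phi_j(v)=0$, so
$$\Phi_j(sx+v)=\sum_{a=1}^{d_j-1}s^{d_j-a}\,\Phi_{j,a}(v),$$
where $\Phi_{j,a}$ is a form of degree $a$ on $A_L$. There are $m$ such forms. Their refined intersection is a zero-cycle class of degree $\prod_j(d_j-1)!=(d-1)!$ on their common zero locus.

Every point of this locus is joined to $x$ by a line in $X$. Hence $(d-1)!\,[x]$ is rationally equivalent to a zero-cycle of degree $(d-1)!$ on $A_L$, and so to $(d-1)!\,[p]$ for any $p\in A(K)$. Thus $\Tor(X)\mid(d-1)!$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torelli}]
Let $\varphi,\psi$ be as in Lemma \ref{lem:stable}. By Proposition \ref{prop:hypersurface}(a),
$$\lambda(\psi\circ\varphi)\equiv1\pmod{d-1}.$$
So $\varphi^*\psi^*$ is a nonzero scalar on the primitive cohomology of $X$, and $\psi^*$ is injective there. This proves (i).

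In the situation of (ii), $\psi^*$ identifies the two primitive cohomology groups, since they have the same dimension and the first has no monodromy invariants. The coefficients of $F+tG$ are algebraically independent over $\bb Q$. We can therefore choose an isomorphism $\bar K\cong\bb C$ under which $X_{\bar K}$ becomes a very general complex hypersurface. Being algebraic, $\psi^*$ is then an isomorphism of rational Hodge structures, and generic Torelli gives $X_{\bar K}\cong X'_{\bar K}$.

A general hypersurface of degree and dimension at least three has no nontrivial automorphism \cite{MM}. Hence this isomorphism is unique, so it is Galois invariant and descends to $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} F.~Bogomolov and Yu.~Prokhorov, On stable conjugacy of finite subgroups of the plane Cremona group, I, \emph{Cent. Eur. J. Math.} 11 (2013).

\bibitem{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.

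\bibitem{CL} A.~Chatzistamatiou and M.~Levine, Torsion orders of complete intersections, \emph{Algebra Number Theory} 11 (2017).

\bibitem{CT16} J.-L.~Colliot-Th\'el\`ene, Non rationalit\'e stable d'hypersurfaces cubiques sur des corps non alg\'ebriquement clos, arXiv:1606.06982.

\bibitem{CT18} J.-L.~Colliot-Th\'el\`ene, Non rationalit\'e stable sur les corps quelconques, arXiv:1806.00606.

\bibitem{CTP} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{Del} P.~Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980).

\bibitem{EG} D.~Edidin and W.~Graham, Equivariant intersection theory, \emph{Invent. Math.} 131 (1998).

\bibitem{EFS} P.~Engel, O.~de Gaay Fortman and S.~Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.

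\bibitem{FL} E.~Fiammengo and M.~L\"uders, On the decomposition of the diagonal for $n$-fold hypersurfaces via cubic $n-1$-folds, preprint (2025).

\bibitem{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Hot} J.~Hotchkiss, The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.

\bibitem{LS} J.~Lange and S.~Schreieder, On the rationality problem for low degree hypersurfaces, \emph{Forum Math. Pi} 13 (2025).

\bibitem{LX} J.~Liang and S.~Xu, Decompositions of the diagonal of complete intersections in products of projective spaces, arXiv:2611.18966.

\bibitem{MM} H.~Matsumura and P.~Monsky, On the automorphisms of hypersurfaces, \emph{J. Math. Kyoto Univ.} 3 (1964).

\bibitem{Sch} S.~Schreieder, Torsion orders of Fano hypersurfaces, \emph{Algebra Number Theory} 15 (2021).

\bibitem{Voi15} C.~Voisin, Unirational threefolds with no universal codimension 2 cycle, \emph{Invent. Math.} 201 (2015).

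\bibitem{Voi17} C.~Voisin, On the universal $\CH_0$ group of cubic hypersurfaces, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{Voi22} C.~Voisin, Schiffer variations and the generic Torelli theorem for hypersurfaces, \emph{Compos. Math.} 158 (2022).

\bibitem{Voi26} C.~Voisin, On the stable birational type of Fano threefolds, arXiv:2611.14417.

\end{thebibliography}

\end{document}
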